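\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\complexes}{\mathbb{C}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\hthree}{\mathbb{H}^3}
\newcommand{\sphere}{\hat{\mathbb{C}}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\teich}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hull}{\operatorname{Hull}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A length--area proof of Thurston's bounded image theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
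Thurston's bounded image theorem was first proved in full by Lecuire and Ohshika, by means of the modern theory of degenerating Kleinian groups.
We give a short proof by classical methods.
It rests on one estimate, which bounds the length of a curve on the skinning surface by the area of a straightened triangulation.
The proof shows that $4|\chi(\partial M)|$ iterations suffice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thurston's hyperbolisation of Haken manifolds ends with a gluing problem.
A closed manifold $N$ has been cut along an incompressible surface, the resulting manifold $M$ is hyperbolic by induction, and one looks for a hyperbolic structure on $M$ which fits together along the cut.
Thurston turned this into a fixed-point problem on Teichm\"uller space, and asserted that some iterate of the map in question has bounded image (see \cite[\S10]{Mo}).

Here is the setting.
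Let $M$ be a compact orientable $3$-manifold, not necessarily connected, which admits a convex compact hyperbolic structure.
Suppose that $\partial M$ is non-empty, incompressible and contains no torus.
The Teichm\"uller space $\teich(\partial M)$ then parametrises the convex compact structures on $M$.
For each such structure, the cover associated with a component $S$ of $\partial M$ is quasi-Fuchsian.
One of its two conformal boundary components is the given structure on $S$.
Recording the other one, for every $S$, defines the \emph{skinning map} $\sigma\colon\teich(\partial M)\to\teich(\overline{\partial M})$, where the bar reverses the orientation.
An orientation-reversing involution $\iota$ of $\partial M$ induces a map $\iota_*\colon\teich(\overline{\partial M})\to\teich(\partial M)$.

\begin{theorem}\label{main}
Let $M$ be as above, and let $\iota$ be an orientation-reversing involution of $\partial M$ which preserves no component.
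Suppose that the closed manifold $N=M/\iota$ is connected and atoroidal, and that $M$ is not an $I$-bundle over a closed surface.
Then for $n=4|\chi(\partial M)|$ the image of $(\iota_*\circ\sigma)^n$ is precompact in $\teich(\partial M)$.
\end{theorem}

The base of the excluded $I$-bundle may be disconnected, so the hypothesis is that some component of $M$ is not an $I$-bundle.
It is necessary, since otherwise $\sigma$ is a homeomorphism.

The written accounts of hyperbolisation \cite{Kap,McM,Mo,Ot} get by with less, namely a bounded orbit or a fixed point.
Kent \cite{Kent} proved that $\sigma$ itself has bounded image when $M$ is acylindrical, using Thurston's compactness theorem \cite{Th1}.
Brock, Bromberg, Canary and Minsky \cite{BBCM} showed that in general $\sigma$ is bounded on the curves which avoid the characteristic submanifold, using the model manifolds of the ending lamination theorem.
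The full theorem, with $n$ depending only on the topology of $M$, is due to Lecuire and Ohshika \cite{LO}; see \cite{Oh} for its history.
Their proof combines Thurston's broken windows theorem \cite{Th3}, Minsky's length estimates \cite{Mi}, results on end invariants and convergence \cite{BBCL,BBCM-gt}, and an analysis of cores and wrapping in geometric limits.

The proof below uses none of these results.
It takes no limits of hyperbolic $3$-manifolds, and it does not use a hyperbolic structure on $N$.
Beyond the definition of $\sigma$, its geometric ingredients are the area bound for a hyperbolic triangle, Koebe's theorem, J{\o}rgensen's inequality and Sullivan's convex hull theorem.

\subsection{Outline}
The skinning surface is the quotient of a disc $V$ in the Riemann sphere, and $V$ contains much of the limit set of $\pi_1(M)$.
Our main estimate, Proposition~\ref{estimate}, says that \emph{a curve on the skinning surface has uniformly bounded length if it can be drawn inside the limit set}.
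The curve may also run along lifts of curves on $\partial M$ already known to be bounded.

To see why, straighten a fixed triangulation of $M$ in an arbitrary convex compact structure.
Its triangles have bounded total area.
Consider the shell of thickness $1$ just outside the convex hull of the complement of $V$.
Only boundedly many translates of this shell pass through any point, so the lifted triangles meet it in bounded area, modulo its stabiliser.
On the other hand, a curve in the limit set is joined to $\partial M$ by an annulus made of triangles from a fixed family, in which each triangle has boundedly many translates under this stabiliser.
This annulus must cross the shell, and crossing costs an area at least proportional to the length of the curve.

The rest is topology.
The curves which are bounded after $n$ iterations fill a subsurface which grows with $n$, and so it soon stops growing.
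At that stage the estimate shows that each complementary region, glued by $\iota$, is homotopic across $M$ into another one.
If there were any such region, this would produce a torus in $N$.

Section~\ref{prelim} fixes notation, Section~\ref{topology} contains the topology, and Section~\ref{bounds} gives two elementary bounds.
The estimate is proved in Section~\ref{skinning} and the theorem in Section~\ref{conclusion}.

Several ideas come from earlier work.
Following unbounded curves backwards across $M$ until a torus appears is the plan of \cite{LO}.
Descending chains of subsurfaces are used there too, and were used to bound the length of essential homotopies in \cite{BCSZ,DeB}.
Straightened triangulations and area comparisons go back to Thurston \cite{Th1,Th3}, and counting sheets by their short loops resembles the proof of his covering theorem \cite{Ca}.
The view of the skinning surface as containing covers of $\partial M$ is central in \cite{McM}.
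When no auxiliary bounded curves are used, the conclusion of Proposition~\ref{estimate} is essentially the main theorem of \cite{BBCM} for convex compact structures.
As far as we know, the length--area argument is new.

\section{Preliminaries}\label{prelim}

\subsection{Haken manifolds}
Throughout, $M$, $\iota$ and $N$ are as in Theorem~\ref{main}.
The manifold $N$ is orientable and Haken.
Its universal cover is therefore $\reals^3$, and all its covers are irreducible.

We use atoroidality in the form that $\pi_1(N)$ contains no $\integers^2$.
This follows from the absence of embedded incompressible tori.
Indeed, otherwise the torus theorem \cite{JS} would make $N$ Seifert fibred, the image of $\partial M$ would be horizontal, and $M$ would be an $I$-bundle.

We also need Scott's core theorem \cite{Sc}: an irreducible $3$-manifold with finitely generated fundamental group contains a compact irreducible $3$-dimensional submanifold whose inclusion is an isomorphism on $\pi_1$.

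\subsection{Kleinian groups and the skinning map}\label{kleinian}
Fix a convex compact structure on $M$ once and for all.
Let $S$ be a component of $\partial M$, and write the component of $M$ containing it as $(\ball\setminus\Lambda)/\Gamma$.
Here $\ball=\hthree\cup\sphere$ is the closed ball, $\Gamma$ is a torsion-free convex cocompact Kleinian group, and $\Lambda$ is its limit set.
Put $\Omega=\sphere\setminus\Lambda$.
Let $U$ be a component of $\Omega$ covering $S$, let $H\cong\pi_1(S)$ be its stabiliser, and put
\[V=\sphere\setminus\overline U.\]
This notation will be used for an arbitrary $S$, and constants may depend on $S$.

A family of subsets of $\ball$ is \emph{null} if, for each $\epsilon>0$, only finitely many members have Euclidean diameter greater than $\epsilon$.
We use the following standard facts.
\begin{enumerate}[(K1)]
\item $U$ is a Jordan domain, and $H$ is quasi-Fuchsian with limit set $\partial U$ \cite[Proposition 7.1]{Mo}.
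In particular $H$ acts properly discontinuously on $\ball\setminus\partial U$.
The set $V\setminus\Lambda$ is the union of the components of $\Omega$ other than $U$.
\item The components of $\Omega$ form a null family, and so do the $\Gamma$-translates of any compact subset of $\ball\setminus\Lambda$.
\item $\Lambda$ is connected and locally connected \cite{AM}.
\end{enumerate}

By Ahlfors--Bers theory, each $X\in\teich(\partial M)$ gives a quasi-conformal homeomorphism $w=w_X$ of $\sphere$ and a representation $\rho=\rho_X$ of $\Gamma$, with $\rho(g)=wgw^{-1}$, such that $w(\Omega)/\rho(\Gamma)$ is the corresponding part of $X$.
The $S$-component of $\sigma(X)$ is $w(V)/\rho(H)$.
So the length of $\gamma\in H$ in $\sigma(X)$ is the translation length of $\rho(\gamma)$ in the Poincar\'e metric of $w(V)$.
The convergence property of Kleinian groups gives one more fact.
\begin{enumerate}[(K4)]
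\item If $x\in\ball\setminus\Lambda$, $g_i\in\Gamma$ and $g_ix\to\xi\in\Lambda$, then $\rho(g_i)\to w(\xi)$ uniformly on compact subsets of $\hthree$.
\end{enumerate}

\begin{lemma}\label{axes}
For every $R$ there is $k_1$ with the following property.
In a Kleinian group whose non-trivial elements are all loxodromic, those which move a given point $x\in\hthree$ by at most $R$ have at most $k_1$ distinct axes.
\end{lemma}

\begin{proof}
After conjugation we may regard $x$ as fixed.
The set $C\subset\mathrm{PSL}_2(\complexes)$ of isometries moving $x$ by at most $R$ is compact.
Choose a neighbourhood $C_0$ of the identity such that $|\tr^2a-4|+|\tr[a,b]-2|<1$ for all $a\in C_0$ and $b\in C$.
Cover $C$ by finitely many sets $C_1,\dots,C_{k_1}$ with $C_j^{-1}C_j\subset C_0$.
If the group has more than $k_1$ elements in $C$, it has a non-trivial element $a$ in $C_0$.
By J{\o}rgensen's inequality \cite{Jo}, $\langle a,b\rangle$ is then elementary for every non-trivial $b$ of the group in $C$, so all such $b$ have the same axis as $a$.
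\end{proof}

\subsection{Convex hulls}
For $Y\subset\sphere$, let $\hull(Y)$ be its closed convex hull in $\hthree$.
The \emph{dome} of a Jordan domain $O$ is the boundary in $\hthree$ of $\hull(\sphere\setminus O)$, with its path metric.
The nearest-point retraction from the outside of this hull onto the dome does not increase lengths of paths.

\begin{theorem}[Thurston, Sullivan, Epstein--Marden \cite{EM}]\label{dome}
The dome of a Jordan domain $O$ is isometric to $\mathbb H^2$.
For a universal constant $\kappa$, there is a $\kappa$-bi-Lipschitz homeomorphism from $O$, with its Poincar\'e metric, to the dome, which commutes with all M\"obius transformations preserving $O$.
\end{theorem}

\begin{lemma}\label{koebe}
Let $z,z'$ be points of a Jordan domain $O$ at Poincar\'e distance at most $1/8$.
Then some half-space of $\hthree$ at distance at least $1$ from $\hull(\sphere\setminus O)$ contains $z$ and $z'$ in the interior of its disc at infinity.
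\end{lemma}

\begin{proof}
Normalise so that $\infty\notin O$, $z=0$, and the Euclidean distance from $0$ to $\partial O$ is $1$.
By Koebe's theorem, the Poincar\'e density at $\zeta$ is at least $1/(2+2|\zeta|)$.
Hence $|z'|\le e^{1/4}-1<e^{-1}$.
The hull lies outside the hemisphere of radius $1$ about $0$, so the half-space under the hemisphere of radius $e^{-1}$ will do.
\end{proof}

\subsection{Geodesics and regions}
Give $\partial M$ the hyperbolic metric coming from the fixed structure.
By a \emph{geodesic} we mean an unoriented primitive closed geodesic in this metric, not necessarily simple.
Two geodesics, possibly equal, \emph{cross} if they have a transverse intersection, that is, if they have lifts with linked endpoints.
Essential loops, or non-trivial elements of $H$, cross if the corresponding geodesics do.
For a set $\cB$ of geodesics, put
\[W(\cB)=\{\text{geodesics which cross no member of }\cB\}.\]
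A geodesic or loop is \emph{bounded on} a subset of Teichm\"uller space if its length function is bounded there.

We identify a finite set $\beta$ of geodesics with its union, a graph in $\partial M$, and write $\tilde\beta$ for its preimage in $\Omega$.
The components of $\partial M\setminus\beta$ lift to convex sets, so they are $\pi_1$-injective.
Those which are not simply connected are the \emph{regions} of $\beta$.
A geodesic belongs to $W(\beta)$ exactly when it is homotopic into a region.

\section{Topological ingredients}\label{topology}

\subsection{Descending chains}

\begin{lemma}\label{chain}
Every set $\cB$ of geodesics has a finite subset $\beta$ with $W(\beta)=W(\cB)$.
If $\cB_0\subset\cB_1\subset\cdots$ are sets of geodesics, then $W(\cB_n)=W(\cB_{n+1})$ for some $n\le 4|\chi(\partial M)|$.
\end{lemma}

\begin{proof}
Write $\chi=|\chi(\partial M)|$.
Both statements follow once we show that finite sets with $W(\beta_0)\supsetneq\dots\supsetneq W(\beta_p)$ can exist only for $p\le4\chi$.

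Let $\partial_j$ be the set of simple geodesics homotopic to peripheral curves of the regions of $\beta_j$.
Let $R_j$ be the union of the interiors of the convex cores of the non-annular regions.
Then $R_j$ is a union of components of $\partial M\setminus\partial_j$, and $W(\beta_j)$ consists of $\partial_j$ and the geodesics contained in $R_j$.
No member of $\partial_j$ crosses a member of $W(\beta_j)$, and $W(\beta_j)$ contains $\partial_l$ for all $l\ge j$.
So a single pants decomposition contains all the $\partial_j$.
It has $3\chi/2$ curves and $\chi$ pairs of pants.

Take as test geodesics the pants curves, one geodesic in the interior of each pair of pants, and, for each pants curve, one geodesic crossing it and no other pants curve.
The set $R_j$ is a union of open pairs of pants and pants curves, and it contains one of these pieces exactly when the associated test geodesic of the second or third kind lies in $W(\beta_j)$.
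Thus $W(\beta_j)$ is determined by the test geodesics it contains.
There are $4\chi$ of them, and at least one is lost at each step.
\end{proof}

\subsection{Paths in the limit set}

\begin{definition}\label{carried}
Let $\beta$ be a finite set of geodesics, and put $\Xi_\beta=\Lambda\cup\tilde\beta$.
A non-trivial element $\gamma\in H$ is \emph{carried by $\Xi_\beta$} if some path in $\Xi_\beta\cap V$ joins a point $z$ to $\gamma z$.

Let $F\subset S$ be a connected $\pi_1$-injective subsurface of finite type which is not simply connected.
We say that $F$ is \emph{essentially homotopic off $\beta$} if $\pi_1(F)\le H$ preserves a component of $U'\setminus\tilde\beta$ for some component $U'\ne U$ of $\Omega$.
\end{definition}

Both notions are invariant under conjugation in $H$.

\begin{lemma}\label{planar}
If no loop in $F$ crosses an element carried by $\Xi_\beta$, then $F$ is essentially homotopic off $\beta$.
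\end{lemma}

\begin{proof}
By (K2), $\Xi_\beta$ is obtained from $\Lambda$ by adding a null family of arcs with endpoints in $\Lambda$, namely the closures of the lifted geodesics.
A continuum is locally connected if and only if it is a finite union of connected sets of arbitrarily small diameter, and it is then locally path-connected \cite{Wh}.
This criterion passes from $\Lambda$ to $\Xi_\beta$: attach each small arc to a piece of $\Lambda$ which it meets, and subdivide the finitely many other arcs.

Hence $Y=(\Xi_\beta\cap V)/H$ is a compact, locally path-connected subset of the closed surface $V/H$.
Nearby points of $Y$ are joined in $Y$ by paths of uniformly small diameter, so every loop close enough to $Y$ is homotopic into $Y$.
We can therefore choose a compact subsurface $A\supset Y$ all of whose essential loops represent elements carried by $\Xi_\beta$.

Identify $V/H$ with $S$ by a homeomorphism inducing the identity on $H$, and let $G$ be a finite connected graph in $F$ carrying $\pi_1(F)$.
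No loop in $F$ crosses a component of $\partial A$, so $G$ can be homotoped off $\partial A$.
If it then lies in $A$, its loops are loops of $A$ which cross no loop of $A$.
This forces $\pi_1(F)$ to be cyclic and conjugate into the group of a boundary curve of $A$, and $G$ can be pushed out of $A$ across that curve.

So $G$ can be homotoped off $Y$.
A component of its preimage is a connected $\pi_1(F)$-invariant subset of $V\setminus\Xi_\beta$.
By (K1), it lies in $U'\setminus\tilde\beta$ for some $U'\ne U$.
\end{proof}

\subsection{Essential homotopies and tori}
The next lemma is the only place where the hypotheses on $N$ and on $I$-bundles enter.

\begin{lemma}\label{torus}
Let $\beta$ be a finite set of geodesics such that $\iota(P)$ is essentially homotopic off $\beta$ for every region $P$ of $\beta$.
Then $\beta$ has no regions.
\end{lemma}

\begin{proof}
The universal cover of $N$ is a union of \emph{blocks}, the universal covers of components of $M$, glued along their boundary planes.
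The group $\pi_1(N)$ acts on the dual tree.
A \emph{sheet} is a block together with a lift of a region to its boundary.
A sheet $P$ has a non-trivial stabiliser $K(P)$.
It also determines an oriented edge $e(P)$ of the tree, dual to the plane containing $P$ and pointing away from its block.
There are finitely many orbits of sheets.

The hypothesis says that for each sheet $P$, the block to which $e(P)$ points has a sheet $P'$, in a different plane, with $K(P)\le K(P')$.
If there is a region, we thus get sheets $P_0,P_1,\dots$ with increasing stabilisers, such that the $e(P_l)$ are the successive edges of a ray.
We have $P_j=tP_i$ for some $i<j$ and $t\in\pi_1(N)$.
Then $t$ is a hyperbolic isometry of the tree, whose axis is made of the translates of $e(P_i),\dots,e(P_{j-1})$ by powers of $t$.
Moreover $K=K(P_i)$ satisfies $t^{-1}Kt\le K$.

Suppose first that $K$ is a closed surface group.
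Then no $K(P_l)$ with $l\ge i$ is free, so these sheets are entire planes.
In each block along the axis, the stabiliser of one boundary plane therefore preserves another.
In the notation of Section~\ref{kleinian}, $H$ preserves some $U'\ne U$.
This gives $\partial U\subset\partial U'$, hence $U'=V$, and the block has just two boundary planes.
So the tree is a line, and in every component of $M$ a boundary subgroup has index at most two.
Every component is then an $I$-bundle \cite[Chapter 10]{He}, contrary to hypothesis.

Otherwise $K$ is free of finite rank, and we use a standard Euler characteristic argument.
The ascending HNN extension of $K$ defined by $k\mapsto t^{-1}kt$ maps onto $G=\langle K,t\rangle$.
Each of its elements has the form $t^pkt^{-q}$.
If such an element is trivial in $G$, then $t^{q-p}=k$ fixes an edge, so $p=q$ and $k=1$.
Thus $G$ is this HNN extension.
It is the fundamental group of the mapping torus of a $\pi_1$-injective self-map of a finite graph, which is an aspherical $2$-complex of Euler characteristic zero.

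Let $C$ be a compact irreducible core of the cover of $N$ associated with $G$.
It is aspherical, hence homotopy equivalent to this complex.
So $C$ is not closed and $\chi(\partial C)=0$, which means that $\partial C$ consists of tori.
As $G$ contains both $t$ and a non-trivial elliptic element, it is not cyclic, and $C$ is not a solid torus.
Hence $\partial C$ is incompressible and $\pi_1(N)$ contains $\integers^2$, a contradiction.
\end{proof}

\section{Two uniform bounds}\label{bounds}

\subsection{Bounded curves and bounded graphs}
We first record a well-known fact about hyperbolic surfaces.

\begin{lemma}\label{graph}
Let $\beta$ be a finite set of geodesics, each bounded on $\cX\subset\teich(\partial M)$.
Then there is $L\ge1$ such that, for every $X\in\cX$, the inclusion of $\beta$ is homotopic to an $L$-Lipschitz map into the hyperbolic surface $X$.
If $\beta$ has no regions, then $\cX$ is precompact.
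\end{lemma}

\begin{proof}
Work in the universal cover of a component of $\partial M$.
Each lift $a$ of a member of $\beta$ has a counterpart $a_X$, the $X$-geodesic line with the same endpoints.
Suppose that lifts $b$ and $b'$ both cross $a$, and let $g$ generate the stabiliser of $a$.
For some $p$, the lines $g^{-p}b$ and $g^pb$ lie on opposite sides of $b'$.
This is a condition on endpoints, so it holds for the counterparts too.
The distance from $a_X\cap b_X$ to $a_X\cap b'_X$ is therefore at most $p$ times the $X$-length of $g$, which is bounded on $\cX$.

For each crossing point $v$, choose equivariantly two lifts through $v$, and send $v$ to the intersection of their counterparts.
By the previous paragraph, a different choice moves the image by a bounded amount, and adjacent crossing points have images a bounded distance apart.
Send edges to geodesic segments, and send each member of $\beta$ without crossing points to its $X$-geodesic, at constant speed.
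As $\beta$ has finitely many edges, this gives $L$.

If there are no regions, $\beta$ carries the fundamental group of each component of $\partial M$.
A fixed generating set then moves some point of the universal cover of $X$ by a bounded amount.
So the holonomy representations lie in a compact set after conjugation, and their limits are again discrete and faithful.
\end{proof}

\subsection{Translates of the shell}
For $X\in\teich(\partial M)$, put
\[\cH_X=\hull\bigl(w_X(\overline U)\bigr),\qquad E_X=\{x\in\hthree : 0<d(x,\cH_X)<1\}.\]
The boundary of $\cH_X$ is the dome of $w_X(V)$.
We call $E_X$ the \emph{shell}.
Both sets are invariant under $\rho_X(H)$.

\begin{lemma}\label{count}
There is $k$ such that, for all $X\in\teich(\partial M)$ and $x\in\hthree$, at most $k$ cosets $Hg\in H\backslash\Gamma$ satisfy $\rho_X(g)x\in E_X$.
\end{lemma}

\begin{proof}
By Theorem~\ref{dome}, $\partial\cH_X/\rho_X(H)$ is a closed hyperbolic surface homeomorphic to $S$.
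Its area is $2\pi|\chi(S)|$, so through each of its points there is an essential loop of length at most some $R_0=R_0(S)$.
Hence, if $\rho_X(g)x\in E_X$, there is a non-trivial $h\in H$ such that $\rho_X(g^{-1}hg)$ moves $x$ by at most $R_0+2$.
By Lemma~\ref{axes}, the elements $g^{-1}hg$ arising in this way lie in at most $k_1$ maximal cyclic subgroups of $\Gamma$.

It remains to bound, for a maximal cyclic subgroup $J$, the number of cosets $Hg$ with $J\cap g^{-1}Hg\ne1$.
This does not involve $X$, so we use the fixed structure.
Let $y$ be a point on the axis of $J$, and let $C\subset\hthree$ be a compact set whose $H$-translates cover $\hull(\partial U)$.
If $J\cap g^{-1}Hg\ne1$, then $gy$ lies on the axis of an element of $H$, hence in $\hull(\partial U)$.
So the coset has a representative $g$ with $gy\in C$.
The number of such $g$ is at most $k_2=\#\{g\in\Gamma: gC\cap C\neq\emptyset\}$, which is finite and independent of $J$.
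Take $k=k_1k_2$.
\end{proof}

\section{Skinning and paths in the limit set}\label{skinning}

We can now prove the main estimate.

\begin{proposition}\label{estimate}
Let $\beta$ be a finite set of geodesics, each bounded on $\cX\subset\teich(\partial M)$.
Then every $\gamma\in H$ carried by $\Xi_\beta$ is bounded on $\sigma(\cX)$.
\end{proposition}

The proof occupies this section.

\subsection{A fixed family of triangles}
Nothing in this subsection depends on a point of $\cX$.
Let $L$ be given by Lemma~\ref{graph}.
Triangulate $M$ so that $\beta$ is a subcomplex whose edges have length at most $1/(8L)$.
Lift the triangulation to $\ball\setminus\Lambda$, and let $\Delta_1,\dots,\Delta_q$ represent the $\Gamma$-orbits of triangles.
All simplices are taken to be closed.

Since $\gamma$ is carried by $\Xi_\beta$, there is a path $\alpha_1\colon\reals\to\Xi_\beta\cap V$ with $\alpha_1(s+1)=\gamma\alpha_1(s)$.
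Choose a path $\alpha_0\colon\reals\to U$ with the same periodicity.
Joining $\alpha_0(s)$ to $\alpha_1(s)$ through $\hthree$, we get a continuous map
\[a\colon\reals\times[0,1]\to\ball\setminus\partial U,\qquad a(s+1,r)=\gamma a(s,r),\]
with $a(\cdot,0)=\alpha_0$, $a(\cdot,1)=\alpha_1$, and $a(s,r)\in\hthree$ for $0<r<1$.

Let $\cF$ be the family, in general infinite, of all triangular faces of tetrahedra which meet $a([0,1]^2)$.
By (K2), the union $Q$ of these tetrahedra with $a([0,1]^2)$ is compact.
It is disjoint from $\partial U$, so by (K1) the number $m$ of elements $h\in H$ with $hQ\cap Q\ne\emptyset$ is finite.
Thus
\begin{equation}\label{multiplicity}
\text{each $H$-orbit of triangles has at most $m$ members in $\cF$.}
\end{equation}

\subsection{Straightening}
Now fix $X\in\cX$, drop it from the notation, and put $u(x)=d(x,\cH)$ for $x\in\hthree$.
We construct a $\rho$-equivariant map $f\colon\ball\setminus\Lambda\to\hthree$.
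All choices below are made equivariantly.

The map of Lemma~\ref{graph} lifts to an equivariant map $\tilde\beta\to w(\Omega)$ which sends $\tilde\beta\cap U'$ into $w(U')$ for each component $U'$ of $\Omega$.
For a vertex $v\in U'$, let $z_v\in w(U')$ be its image under this map if $v\in\tilde\beta$, and let $z_v=w(v)$ otherwise.
If $vv'$ is an edge of $\tilde\beta$, then $z_v$ and $z_{v'}$ are at Poincar\'e distance at most $1/8$ in $w(U')$.
Assign to this edge a half-space given by Lemma~\ref{koebe}.

Choose $f(v)\in\hthree$ so close to $z_v$ that it lies in $\hull(w(U'))$ and in the half-spaces assigned to the finitely many edges of $\tilde\beta$ at $v$.
Send the vertices in $\hthree$ anywhere.
Extend $f$ continuously so that each simplex $\Delta$ is mapped into the convex hull $\Delta^*$ of the images of its vertices.
For a triangle $\Delta$, the set $\Delta^*$ is a possibly degenerate geodesic triangle, of area less than $\pi$.

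Let $Z$ be the $H$-invariant subcomplex formed by the simplices on which $u\circ f\ge1$.
The map $f$ has three properties.
\begin{enumerate}[(a)]
\item $u\circ f=0$ on $U$.
Indeed, the vertices in $U$ are mapped into the convex set $\cH$.
\item $Z$ contains $\tilde\beta\cap V$.
Indeed, an edge of $\tilde\beta$ in $U'\ne U$ is mapped into a half-space at distance at least $1$ from $\hull(\sphere\setminus w(U'))$, and this hull contains $\cH$.
\item $Z\cup\Lambda$ contains a neighbourhood of $\Lambda\cap V$ in $\ball$.
Indeed, if simplices accumulate at $\xi\in\Lambda\cap V$, then by (K2) and (K4) their images converge to $w(\xi)\in w(V)$, and $u$ tends to infinity there.
\end{enumerate}
The neighbourhood in (c) depends on $X$, and no uniformity is needed.

\begin{lemma}\label{annulus}
There is a map $\phi$ from a compact annulus to $(\ball\setminus\Lambda)/\langle\gamma\rangle$ whose image lies in the projection of the union of $\cF$.
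Its boundary loops represent $\gamma$; one lies in $U/\langle\gamma\rangle$ and the other in $Z/\langle\gamma\rangle$.
\end{lemma}

\begin{proof}
The set $I=\alpha_1^{-1}(\Lambda)$ is closed and $1$-periodic.
By (c) and compactness, there are a periodic neighbourhood $I'$ of $I$ and $\epsilon\in(0,1)$ such that $a(I'\times[1-\epsilon,1])\subset Z\cup\Lambda$.
Choose a continuous periodic function $\eta\colon\reals\to[1-\epsilon,1]$ which is less than $1$ on $I$ and equal to $1$ off $I'$.
The restriction of $a$ to $\{(s,r):r\le\eta(s)\}$ avoids $\Lambda$.
Moreover $a(s,\eta(s))\in Z$ for all $s$, by the choice of $I'$ when $s\in I'$, and by (b) otherwise.

This restriction descends to a map of a compact annulus into $(\ball\setminus\Lambda)/\langle\gamma\rangle$.
Let $\phi$ be a simplicial approximation to it.
The approximation moves each image point within the smallest simplex containing it, so the boundary loops stay in the subcomplexes $U/\langle\gamma\rangle$ and $Z/\langle\gamma\rangle$.
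For the same reason the image of $\phi$, which is in the $2$-skeleton, lies in the projection of the union of $\cF$.
\end{proof}

\subsection{Completion of the proof of Proposition~\ref{estimate}}
Let $\ell>0$ be the translation length of $\rho(\gamma)$ on the dome $\partial\cH\cong\mathbb H^2$.
Define $\theta\colon\hthree\setminus\cH\to\reals$ as the nearest-point retraction to the dome, followed by orthogonal projection, within the dome, to the axis of $\rho(\gamma)$.
We identify this axis isometrically with $\reals$ so that $\theta(\rho(\gamma)x)=\theta(x)+\ell$.
Both $u$ and $\theta$ are locally $1$-Lipschitz.

Define a continuous $\rho(\gamma)$-invariant map $\Phi\colon\hthree\to\complexes$ by
\[\Phi(x)=u(x)\,e^{2\pi i\theta(x)/\ell}\quad\text{for }x\notin\cH,\qquad\Phi(x)=0\quad\text{for }x\in\cH.\]
Consider the map $\Phi\circ f\circ\phi$ on the annulus of Lemma~\ref{annulus}.
By (a), it sends one boundary loop to $0$.
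It sends the other to a loop in $\{|z|\ge1\}$ which winds once around $0$.
So its image contains the open unit disc.
In other words, the map $(u,\theta\bmod\ell)$ sends $\bigcup_{\Delta\in\cF}(\Delta^*\cap E)$ \emph{onto} the cylinder $(0,1)\times\reals/\ell\integers$, whose area is $\ell$.
On each geodesic triangle the Jacobian of this map is at most $1$ almost everywhere.
Hence
\begin{equation}\label{lower}
\ell\le\sum_{\Delta\in\cF}\area(\Delta^*\cap E).
\end{equation}

If $\Delta=g\Delta_j$, the corresponding term is the area of $\{x\in\Delta_j^*:\rho(g)x\in E\}$.
It depends only on $j$ and the coset $Hg$, and by \eqref{multiplicity} each pair $(j,Hg)$ occurs at most $m$ times.
So \eqref{lower} and Lemma~\ref{count} give
\[\ell\le m\sum_{j=1}^q\int_{\Delta_j^*}\#\{Hg:\rho(g)x\in E\}\,dA(x)\le\pi mqk.\]
By Theorem~\ref{dome}, the length of $\gamma$ in $\sigma(X)$ is at most $\kappa\pi mqk$.
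None of these constants depends on $X$. \qed

\section{The proof of Theorem~\ref{main}}\label{conclusion}

Let $\cX_n$ be the image of $(\iota_*\circ\sigma)^n$, and let $\cB_n$ be the set of geodesics bounded on $\cX_n$.
The sets $\cX_n$ decrease, so the sets $\cB_n$ increase.
By Lemma~\ref{chain}, there are $n\le4|\chi(\partial M)|$ and a finite set $\beta\subset\cB_n$ such that
\[W(\beta)=W(\cB_n)=W(\cB_{n+1}).\]

Let $P$ be a region of $\beta$.
No loop in $P$ crosses a member of $\cB_{n+1}$.
Since $\cX_{n+1}=\iota_*(\sigma(\cX_n))$, no loop in $\iota(P)$ crosses a curve bounded on $\sigma(\cX_n)$.
Apply Proposition~\ref{estimate} with $\cX=\cX_n$ and with $S$ the component of $\partial M$ containing $\iota(P)$.
It shows that no loop in $\iota(P)$ crosses an element carried by $\Xi_\beta$.
By Lemma~\ref{planar}, $\iota(P)$ is essentially homotopic off $\beta$.

As this holds for every region, Lemma~\ref{torus} shows that $\beta$ has no regions.
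By Lemma~\ref{graph}, $\cX_n$ is precompact, and therefore so is its subset $\cX_{4|\chi(\partial M)|}$. \qed

\end{document}
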